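# A short proof of the Deser–Schwimmer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alexakis proved that a scalar Riemannian invariant whose integral is conformally invariant is the sum of a local conformal invariant, a divergence, and a multiple of the Pfaffian. We give a short proof in every dimension, using only textbook results. The theorem follows from two exactness statements in a double complex, one for the divergence and one for the conformal variation. The main point is that the module of linearized Weyl curvatures is self-dual in low weights. This duality exchanges translations with special conformal transformations, so one Koszul computation gives both statements.

## 1. Introduction

Give $\nabla^jR$ weight $j+2$, and let weights add under products and contractions. Our weights are the negatives of those in [1, 2].

**Theorem.** *Let $P(g)$ be a linear combination of complete contractions of tensors $\nabla^{j_1}R\otimes\dots\otimes\nabla^{j_k}R$ of weight $n$. Suppose that*
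$$\int_M P(e^{2\phi}g)\,dV_{e^{2\phi}g}=\int_M P(g)\,dV_g$$
*for every closed Riemannian $n$-manifold $(M,g)$ and every $\phi\in C^\infty(M)$. Then*
$$P=W+\operatorname{div}T+c\operatorname{Pf}.$$
*Here $W$ is a linear combination of complete contractions satisfying $W(e^{2\phi}g)=e^{-n\phi}W(g)$, the vector field $T$ is a linear combination of partial contractions of weight $n-1$, $c$ is a constant, and $\operatorname{Pf}$ is the Pfaffian of the curvature.*

### Previous work

Deser and Schwimmer [9] conjectured the theorem, following computations in low dimensions [4]. Branson, Gilkey and Pohjanpelto [7] treated locally conformally flat metrics. Alexakis proved the general case in a series of six papers [2] and a monograph of about 450 pages [1]. The statement above is Theorem 1.1 of the fifth paper, with the constant $c$ made explicit. His proof uses the ambient metric, a "super divergence formula", and a multiple induction on types of contractions. It is the only complete proof I know.

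Boulanger [5] and Boulanger, François and Lazzarini [6] approach the classification through the descent equations of BRST cohomology. They determine the part of a cocycle that is free of Weyl curvature and complete it to the Euler density. To obtain the theorem this way, one must also show that a descent ending in a curvature-dependent term can be shortened. I am not aware of a proof of that statement there or elsewhere. It is Proposition B below, and the closing remark shows that it is not a formal property of descent equations.

### What is new

The new result is Proposition B, together with its proof by self-duality (Lemmas 5 and 6). It yields a proof of the full theorem that uses nothing from [1, 2]. The proof needs no ambient metric, no construction or classification of local conformal invariants, and no case analysis of contractions. It also avoids the diffeomorphism cohomology, the Weyl-covariant tensor calculus and the explicit descent of the Euler density used in [5, 6].

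Several ingredients are borrowed ideas, proved here in the form needed.

- The descent and the filtration by degree in the curvature are as in [5, 6].
- Proposition A is a version of the covariant Poincaré lemma [3, 11].
- Lemma 4 is the Casselman–Osborne lemma [8], with the dimension-shifting proof of [14].
- The last step of Lemma 5 is the usual argument with Shapovalov's contravariant form. Representation theory was applied to the linearized curvature in a related way by Graham and Hirachi [12].

### Conventions and standard facts

For odd $n$ there are no complete contractions of weight $n$. For $n=2$, $P$ is a multiple of the scalar curvature. So assume $n=2m\ge4$. Put $V=\mathbb R^n$, with flat metric $g_0$, and $G=O(n)$.

Besides the Chern–Gauss–Bonnet theorem and elementary representation theory, we use four classical facts.

1. **Weyl's theorem.** A $G$-equivariant polynomial expression in tensors is a linear combination of contractions formed with the metric.
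2. **Normal coordinates** [10]. A metric $g_0+h$ near $0\in V$ is in normal coordinates if and only if $\sum_b h_{ab}x_b=0$. In normal coordinates, the Taylor coefficients of the metric and of a function $\phi$ are universal polynomials in the components of the $\nabla^jR$ and $\nabla^j\phi$ at the origin, and conversely.
3. **Liouville's theorem.** The conformal Killing fields of $g_0$ are spanned by the translations $\partial_a$, the rotations, and
$$D=\sum_a x_a\partial_a,\qquad K_a=\tfrac12|x|^2\partial_a-x_aD .$$
They form a Lie algebra $\mathfrak g$ with complexification $\mathfrak{so}(n+2,\mathbb C)$.
4. **Harish-Chandra's theorem** [13, §23.3]. Let $\rho$ be half the sum of the positive roots of a complex semisimple Lie algebra. If highest weight modules with highest weights $\mu,\mu'$ have the same central character, then $\mu+\rho$ and $\mu'+\rho$ are conjugate under the Weyl group.

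## 2. Reduction to two exactness statements

Consider functions $F(g,e;\phi_1,\dots,\phi_q)$ of a metric $g$ near a point $y$ of an $n$-manifold, an orthonormal frame $e$ at $y$, and smooth functions $\phi_i$. Let $\mathcal A^q$ be the space of those $F$ that are

- universal polynomials in the components in the frame $e$ of $\nabla^jR$ $(j\ge0)$ and $\nabla^j\phi_i$ $(j\geq1)$, and
- multilinear and alternating in $\phi_1,\dots,\phi_q$.

Undifferentiated $\phi_i$ are not allowed. Under the wedge product in the $\phi_i$, the sum $\mathcal A=\bigoplus_q\mathcal A^q$ is an algebra. The group $G$ acts on it by changing the frame. It is graded by weight: $F$ has weight $w$ if replacing $(g,e)$ by $(t^2g,e/t)$ multiplies $F$ by $t^{-w}$.

Define the conformal variation $s:\mathcal A^q\to\mathcal A^{q+1}$ by
$$(sF)(g,e;\phi_0,\dots,\phi_q)=\sum_i(-1)^i\frac{d}{dt}\Big|_{t=0}F\big(e^{2t(\phi_i-\phi_i(y))}g,\;e;\;\phi_0,\dots,\widehat{\phi_i},\dots,\phi_q\big).$$
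The transformation laws of $\nabla$ and $R$ show that $sF\in\mathcal A^{q+1}$. This is the formula for the exterior derivative on the vector space of conformal factors, so $s$ is an odd derivation and $s^2=0$. It preserves weight and commutes with $G$.

Give $V$ weight $1$, let a subscript $w$ denote the part of weight $w$, and put
$$C^{r,q}=(\Lambda^rV\otimes\mathcal A^q)^G_n .$$
An element $\alpha\in C^{r,q}$ is a natural $r$-vector field of weight $n-r$, depending on $q$ functions. By Weyl's theorem it is a linear combination of contractions. Define
$$\operatorname{div}:C^{r,q}\to C^{r-1,q},\qquad(\operatorname{div}\alpha)^{b_2\dots b_r}=\nabla_a\alpha^{ab_2\dots b_r}.$$

The $r$-vector density $\alpha\,dV_g$ is unchanged by constant rescalings of $g$. Hence $(s\alpha)\,dV_g$ is the alternating sum of the variations of $\alpha\,dV_g$ under $g\mapsto e^{2t\phi_i}g$. On multivector densities, $\operatorname{div}$ is the coordinate divergence, which does not involve the metric. Therefore
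$$\operatorname{div}^2=0,\qquad s\operatorname{div}=\operatorname{div}s .$$
Moreover, if $W\in C^{0,0}$ and $sW=0$, then $W\,dV$ is constant along each path $e^{2t\phi}g$. So $W$ is a local conformal invariant.

**Proposition A.** *Let $r\ge1$ and $q\ge0$. If $\alpha\in C^{r,q}$ and $\operatorname{div}\alpha=0$, then $\alpha\in\operatorname{div}C^{r+1,q}$.*

**Proposition B.** *Let $1\le q<m$. If $\alpha\in C^{q,q}$ and $s\alpha=0$, then $\alpha\in sC^{q,q-1}$.*

**Proof of the Theorem, given A and B.** A *descent* of $P$ is a sequence $\alpha_q\in C^{q,q}$, $0\le q\le m$, with
$$\alpha_0=P,\qquad s\alpha_{q-1}=\operatorname{div}\alpha_q\quad(1\le q\le m).$$

*Step 1: $P$ has a descent.* Use the Leibniz rule to move all derivatives but one off $\phi$. This gives
$$(sP)(\phi)=J^a\nabla_a\phi+\operatorname{div}\gamma(\phi),\qquad J\in C^{1,0},\quad\gamma\in C^{1,1}.$$
By hypothesis $\int_M(sP)(\phi)\,dV=0$ for all $\phi$, so $\operatorname{div}J=0$ on every closed manifold. Every finite jet of a metric occurs on a closed manifold, so $\operatorname{div}J=0$ in $C^{0,0}$.

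By Proposition A, $J^b=\nabla_aB^{ab}$ with $B\in C^{2,0}$. Since $B$ is skew, $J^b\nabla_b\phi=\nabla_a(B^{ab}\nabla_b\phi)$. Thus $sP=\operatorname{div}\alpha_1$ for some $\alpha_1\in C^{1,1}$.

Once $\alpha_q$ is found for some $q\ge1$, we have $\operatorname{div}(s\alpha_q)=s^2\alpha_{q-1}=0$. Proposition A then gives $\alpha_{q+1}$.

*Step 2: if $\alpha_m=0$, then $P=W+\operatorname{div}T$.* By downward induction on $q$ we find $\beta_q\in C^{q+1,q}$ with
$$s(\alpha_q-\operatorname{div}\beta_q)=0 .$$
Start with $\beta_{m-1}=0$. Given $\beta_q$ with $q\ge1$, Proposition B gives $\beta_{q-1}$ with $\alpha_q-\operatorname{div}\beta_q=s\beta_{q-1}$. Then
$$s\alpha_{q-1}=\operatorname{div}\alpha_q=s\operatorname{div}\beta_{q-1},$$
as required. Finally, take $T=\beta_0$ and $W=P-\operatorname{div}\beta_0$.

*Step 3: the Pfaffian removes $\alpha_m$.* An element of $\mathcal A^m$ of weight $m$ can involve only the first derivatives of the $\phi_i$. So $C^{m,m}=(\Lambda^mV\otimes\Lambda^mV)^G$. This space is one-dimensional, spanned by $\nabla\phi_1\wedge\dots\wedge\nabla\phi_m$.

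By Chern–Gauss–Bonnet, $\operatorname{Pf}$ satisfies the hypothesis of the Theorem, so it has a descent $(\eta_q)$. If $\eta_m=0$, Step 2 gives $\operatorname{Pf}=W+\operatorname{div}T$. But $W$ vanishes on the round sphere, which is locally conformally flat, and this contradicts $\chi(S^n)=2$.

Hence $\eta_m\neq0$, and $\alpha_m=c\,\eta_m$ for some constant $c$. Apply Step 2 to the descent $(\alpha_q-c\,\eta_q)$ of $P-c\operatorname{Pf}$. ∎

It remains to prove the two propositions.

## 3. Linearized curvature and Proposition A

### Koszul homology

A *module* is a graded space $N=\bigoplus_{w\in\mathbb Z}N_w$ with the following structure. Each $N_w$ is a finite-dimensional representation of $G$, and $N_w=0$ for $w\ll0$. There are commuting operators $\partial_1,\dots,\partial_n$ of weight $1$, which transform under $G$ as the basis of $V$. On tensor products they act by the Leibniz rule.

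Let $H_j(N)$ be the homology of the Koszul complex
$$\cdots\to\Lambda^jV\otimes N\xrightarrow{\ \sum_a\iota_a\otimes\partial_a\ }\Lambda^{j-1}V\otimes N\to\cdots,$$
where $\iota_a$ is the interior product. It is a graded representation of $G$, and $H_0(N)=N/\sum_a\partial_aN$. If $N$ is free over $\mathbb R[\partial]=\mathbb R[\partial_1,\dots,\partial_n]$, then $H_j(N)=0$ for $j\ge1$.

Let $\mathsf{Fun}$, $\mathsf{Vec}$, $\mathsf{Sym}$, $\mathsf{Sym}^\circ$ be the graded duals of the spaces of polynomial functions, vector fields, symmetric 2-tensor fields, and trace-free symmetric 2-tensor fields on $V$. Their elements are finite linear combinations of Taylor coefficients at $0$, so they can also be evaluated on smooth fields.

With $(\partial_af)(h)=f(\partial_ah)$, all four are free modules. A Taylor coefficient of order $j$ has weight $j$, except in $\mathsf{Vec}$, where it has weight $j-1$. Define submodules
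$$\begin{aligned}
\Phi&=\{f\in\mathsf{Fun}: f(1)=0\},\\
\mathcal R&=\{f\in\mathsf{Sym}: f(\mathcal L_Yg_0)=0\text{ for all vector fields }Y\},\\
\mathcal W&=\{f\in\mathcal R: f(\phi g_0)=0\text{ for all functions }\phi\}.
\end{aligned}$$
One may think of $\mathcal R$ and $\mathcal W$ as the derivatives of the linearized Riemann and Weyl tensors. We use only the definitions.

Let $\mathfrak e\subset\mathfrak g$ be the space of Killing fields. The map $Y\mapsto\mathcal L_Yg_0$ has kernel $\mathfrak e$, and its trace-free part has kernel $\mathfrak g$. Dualizing, we obtain exact sequences of modules
$$\begin{gathered}
0\to\Phi\to\mathsf{Fun}\to\mathbb R\to0,\\
0\to\mathcal R\to\mathsf{Sym}\to\mathsf{Vec}\to\mathfrak e^*\to0,\\
0\to\mathcal W\to\mathsf{Sym}^\circ\to\mathsf{Vec}\to\mathfrak g^*\to0 .
\end{gathered}\tag{1}$$
The module $\mathfrak e^*$ consists of $V$ in weight $-1$ and $\Lambda^2V$ in weight $0$. The module $\mathfrak g^*$ consists of $V$, $\Lambda^2V\oplus\mathbb R$ and $V$ in weights $-1$, $0$ and $1$.

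**Lemma 1.** *For $j\ge1$ there are isomorphisms of graded representations of $G$*
$$H_j(\mathcal R^{\otimes k}\otimes\Phi^{\otimes q})\cong H_{j+2k+q}\big((\mathfrak e^*)^{\otimes k}\big),\qquad H_j(\mathcal W^{\otimes k})\cong H_{j+2k}\big((\mathfrak g^*)^{\otimes k}\big).$$

*Proof.* If $L=\mathbb R[\partial]\otimes E$ is free and $Q$ is any module, then $L\otimes Q$ is free on $E\otimes Q$. Indeed, $p(\partial)(u\otimes v)$ equals $(p(\partial)u)\otimes v$ plus terms of lower polynomial degree in the first factor.

So for an exact sequence $0\to N\to L\to N'\to0$ with $L$ free, the long exact homology sequence gives
$$H_j(N\otimes Q)\cong H_{j+1}(N'\otimes Q)\qquad(j\ge1).$$
Split the sequences (1) into short exact sequences and apply this to one tensor factor at a time. ∎

**Lemma 2.** *If $r<n$, the character $\det$ of $G$ does not occur in $V^{\otimes r}$.*

*Proof.* Each component of a tensor of rank $r$ omits some index value $a$. Reflection in the $a$-th coordinate fixes this component and has determinant $-1$. So the component vanishes if the tensor transforms by $\det$. ∎

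### The structure of $\mathcal A$

Let $\mathcal N$ be the space of polynomial symmetric 2-tensors $h$ with $\sum_bh_{ab}x_b=0$. Use the inner product on polynomials for which multiplication by $x_b$ is adjoint to $\partial_b$. Then $\mathcal N$ is the orthogonal complement of the space of all $\mathcal L_Yg_0$. Thus restriction identifies $\mathcal R$ with the graded dual of $\mathcal N$.

A metric in normal coordinates agrees with $g_0$ to first order. Hence $\mathcal R$ and $\mathcal W$ have only weights $\ge2$.

Regard $f\in\mathcal R$ and $f'\in\Phi$ as elements of $\mathcal A^0$ and $\mathcal A^1$ by setting
$$f(g,e)=f(\exp_e^*g-g_0),\qquad f'(g,e;\phi)=f'(\exp_e^*\phi),$$
where $\exp_e$ is the exponential map in the frame $e$. Fact 2 now says that
$$\mathcal A^q=\bigoplus_{k\ge0}S^k\mathcal R\otimes\Lambda^q\Phi ,$$
compatibly with weights and with $G$.

Call $k$ the *degree*. The degree $k$ part of $F$ is the coefficient of $\epsilon^k$ when $F$ is evaluated on $g_0+\epsilon h$, $h\in\mathcal N$, in the standard frame at $0$. Elements of $C^{r,q}$ have degree at most $m$.

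**Lemma 3.** *Let $g_\epsilon=g_0+\epsilon h+O(\epsilon^2)$ be any smooth family of metrics near $y\in V$. Let $e_\epsilon$ be a smooth family of $g_\epsilon$-orthonormal frames at $y$, with $e_0$ standard. Then for $f\in\mathcal R$,*
$$f(g_\epsilon,e_\epsilon)=\epsilon f\big(h(y+\cdot)\big)+O(\epsilon^2).$$

*Proof.* The exponential map has the form $x\mapsto y+x+\epsilon Y(x)+O(\epsilon^2)$. It pulls $g_\epsilon$ back to $g_0+\epsilon\big(h(y+\cdot)+\mathcal L_Yg_0\big)+O(\epsilon^2)$, and $f$ annihilates $\mathcal L_Yg_0$. ∎

**Proof of Proposition A.** Covariant differentiation in the direction $e_a$ is a derivation $\nabla_a$ of $\mathcal A$. On generators it equals $\partial_a$ plus terms of higher degree. For $\Phi$ this follows by evaluating on $g_0$. For $\mathcal R$ it follows by differentiating the formula of Lemma 3 in $y$, using parallel frames.

Hence $\operatorname{div}=\sum_a\iota_a\otimes\nabla_a$ is the Koszul differential plus terms that raise the degree. We claim that
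$$H_r(S^k\mathcal R\otimes\Lambda^q\Phi)^G_n=0\qquad(r\ge1).\tag{2}$$
The module in (2) is a direct summand of $\mathcal R^{\otimes k}\otimes\Phi^{\otimes q}$. By Lemma 1, it suffices to show that $\Lambda^pV\otimes(\mathfrak e^*)^{\otimes k}$ has no nonzero invariant of weight $n$, where $p=r+2k+q$.

The weights of $\mathfrak e^*$ are $\le0$, so weight $n$ occurs only if $p=n$. The weight $n$ part is then $\det\otimes(\Lambda^2V)^{\otimes k}$, with $2k<n$. It has no nonzero invariant, by Lemma 2. This proves (2).

Now let $\operatorname{div}\alpha=0$. The lowest degree part of $\alpha$ is a Koszul cycle. By (2), it is the Koszul boundary of some $\beta\in C^{r+1,q}$ of the same degree. Replacing $\alpha$ by $\alpha-\operatorname{div}\beta$ raises the lowest degree. After finitely many steps we reach $0$. ∎

## 4. Self-duality of $\mathcal W$

### Conformal modules

For $X\in\mathfrak g$, define $\phi_X$ by $\mathcal L_Xg_0=-2\phi_Xg_0$. Then $\phi_D=-1$ and $\phi_{K_a}=x_a$. For a symmetric 2-tensor $h$, put
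$$X\cdot h=\mathcal L_Xh+2\phi_Xh .$$
This is the Lie derivative of $h$ regarded as an endomorphism field, so it preserves trace-free tensors and multiples of $g_0$. Also
$$X\cdot\mathcal L_Yg_0=\mathcal L_{\mathcal L_XY}\,g_0-2(Y\phi_X)g_0 .$$

Give $\mathfrak g$ the negative of the usual bracket of vector fields. Then $(Xf)(h)=f(X\cdot h)$ defines a representation of $\mathfrak g$ on $\mathsf{Sym}^\circ$ that preserves $\mathcal W$. Likewise $(Xf)(Y)=f(\mathcal L_XY)$ defines a representation on $\mathfrak g^*$.

These are *conformal modules*. By this we mean modules with a $G$-equivariant action of $\mathfrak g$ in which the translations act by the $\partial_a$, the rotations act by the derivative of the $G$-action, and $D$ acts by the weight. The $K_a$ then lower weight by $1$.

The inversion $x\mapsto2x/|x|^2$ induces an automorphism $\theta$ of $\mathfrak g$ that commutes with $G$. It exchanges $\partial_a$ and $K_a$, sends $D$ to $-D$, and fixes the rotations. For a conformal module $N$, let $N^\vee=\bigoplus_wN_w^*$, with the dual action of $G$ and with
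$$(Xu)(f)=-u\big(\theta(X)f\big).$$
This is a conformal module, and $N^\vee_w\cong N_w$ as representations of $G$. The operation $\vee$ is exact, involutive, and compatible with tensor products. By construction,
$$\partial_a\text{ on }N^\vee\text{ is minus the transpose of }K_a\text{ on }N.\tag{3}$$

### Labels

In this subsection we complexify. Let $\mathfrak l$ be spanned by $D$ and the rotations, and let $\mathfrak p$ be spanned by $\mathfrak l$ and the $K_a$. For a representation $E$ of $\mathfrak l$, put
$$\operatorname{Ind}E=U(\mathfrak g)\otimes_{U(\mathfrak p)}E,$$
where the $K_a$ act on $E$ by zero.

An irreducible finite-dimensional $E$ has a *type* $(w,\lambda)$. Here $w$ is the eigenvalue of $D$, and $\lambda_1\ge\dots\ge\lambda_{m-1}\ge|\lambda_m|$ is the highest weight for $\mathfrak{so}(n)$. Define the *label* of this type to be the multiset
$$\{\,|m-w|,\ \lambda_1+m-1,\ \lambda_2+m-2,\ \dots,\ \lambda_{m-1}+1,\ |\lambda_m|\,\}.$$

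Take $-D$ as the first Cartan coordinate of $\mathfrak{so}(n+2,\mathbb C)$. Then $\operatorname{Ind}E$ is a highest weight module with highest weight $(-w,\lambda)$, and $\rho=(m,m-1,\dots,0)$. So the label lists the absolute values of the entries of $(-w,\lambda)+\rho$. The Weyl group acts by signed permutations. By Harish-Chandra's theorem, the central character of $\operatorname{Ind}E$ therefore determines the label of $E$.

**Lemma 4** (Casselman–Osborne). *Suppose the centre of $U(\mathfrak g)$ acts on $N$ by a character $\chi$. Then all types occurring in the spaces $H_j(N)$, $j\geq 0$, have the same label, which depends only on $\chi$.*

We call it the label of $N$.

*Proof.* A central element $z$ commutes with $\mathfrak l$, and in particular with $D$. By the Poincaré–Birkhoff–Witt theorem,
$$z=z_0+\sum_{a,b}\partial_a\,u_{ab}\,K_b$$
with $u_{ab}\in U(\mathfrak g)$ and $z_0$ central in $U(\mathfrak l)$.

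For an arbitrary representation $Q$ of $\mathfrak g$, both $z$ and $\mathfrak l$ act naturally on the Koszul complex. We claim that $z$ and $z_0$ agree on $H_j(Q)$. This is clear for $j=0$. For $j\ge1$, write $Q=L/Q'$ with $L$ free over $U(\mathfrak g)$, and hence free over $\mathbb C[\partial]$. The connecting map $H_j(Q)\to H_{j-1}(Q')$ is injective and commutes with $z$ and $\mathfrak l$. The claim follows by induction.

So if $E$ occurs in $H_j(N)$, then $z_0$ acts on $E$ by $\chi(z)$. By the displayed formula, $\operatorname{Ind}E$ has central character $\chi$. ∎

We need three labels. Put
$$\ell_0=\{m,m-1,m-2,\dots,0\},\qquad \ell_1=\{m+1,m,m-2,\dots,0\}.$$

**(a)** *For $q<m$, the representation $\Lambda^qV$ placed in weight $n-q$ has label $\ell_0$.* It is irreducible with $\lambda=(1^q,0^{m-q})$. This contributes all of $m,\dots,0$ except $m-q$, and $|m-w|=m-q$.

**(b)** *A nontrivial irreducible finite-dimensional representation of $\mathfrak g$ has label different from $\ell_0$.* Its highest weight $\mu$ survives in $H_0$. Since $\mu$ is dominant and nonzero, $\|\mu+\rho\|>\|\rho\|$.

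**(c)** *The modules $\mathcal W$ and $\mathcal W^\vee$ have label $\ell_1$.* The module $\mathsf{Sym}^\circ$ is generated by its weight $0$ part. That part is killed by the $K_a$ and is irreducible of type $(0,(2,0,\dots,0))$, whose label is $\ell_1$. So the centre acts by scalars on $\mathsf{Sym}^\circ$, and hence also on $(\mathsf{Sym}^\circ)^\vee$. In both modules the weight $0$ part survives in $H_0$, so both have label $\ell_1$. Finally, $\mathcal W$ is a submodule of the first, and $\mathcal W^\vee$ is a quotient of the second.

### The two main lemmas

**Lemma 5** (self-duality). *There are $G$-isomorphisms $\mathcal W_w\cong\mathcal W^\vee_w$, for $w\le n-3$, that commute with the maps $\partial_a$ between these weights.*

*Proof.* For $n=4$ these spaces are zero, so let $m\ge3$. Let $N$ be either $\mathcal W$ or $\mathcal W^\vee$. We first show that
$$H_0(N)_w=0\qquad(3\le w\le n-3).\tag{4}$$

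Suppose a type $(w,\lambda)$ occurs in this space. Its label is $\ell_1$, and $|m-w|\le m-3$. So the three largest entries $m+1,m,m-2$ of $\ell_1$ come from $\lambda_1,\lambda_2,\lambda_3$. This forces $\lambda_2=2$ and $|\lambda_3|=1$.

On the other hand, $N_w$ embeds in $S^wV\otimes S^2V$. The constituents of $S^wV$ are spaces of harmonic polynomials, with highest weights $(j,0,\dots,0)$. Every highest weight in a tensor product $E\otimes E'$ with $E$ irreducible is the highest weight of $E$ plus a weight of $E'$. Thus $\lambda=(j,0,\dots,0)+\nu$ for a weight $\nu$ of $S^2V$. This gives $|\lambda_2|+|\lambda_3|\le2$, a contradiction. So (4) holds.

Apply (4) to $N^\vee$ and transpose, using (3). We obtain:
$$\text{for }3\le w\le n-3,\text{ no nonzero element of }N_w\text{ is killed by all the }K_a.\tag{5}$$

The lowest weight space $N_2$ is isomorphic to $\mathcal W_2$ and is killed by the $K_a$. So there is a map of conformal modules
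$$\pi:\operatorname{Ind}\mathcal W_2\to N$$
that is bijective in weight $2$. By (4), it is surjective in weights $\le n-3$. By (5), an element $u$ of weight $w$, with $2\le w\le n-3$, lies in $\ker\pi$ if and only if
$$K_{a_1}\cdots K_{a_{w-2}}u=0\quad\text{for all }a_1,\dots,a_{w-2}.$$
This condition does not involve $N$. So in weights $\le n-3$, the modules $\mathcal W$ and $\mathcal W^\vee$ are the same quotient of $\operatorname{Ind}\mathcal W_2$. ∎

**Lemma 6** (vanishing). *For $1\le q<m$ and $k\ge0$, the representation $\Lambda^qV$ of $G$ does not occur in $H_q\big((\mathcal W^\vee)^{\otimes k}\big)_{n-q}$.*

*Proof.* For $k=0$, the homology lies in weight $q\ne n-q$. For $k=1$, the claim follows from Lemma 4 with (a) and (c), since $\ell_0\ne\ell_1$.

Let $k\ge2$. The homology in question is computed from the parts of $(\mathcal W^\vee)^{\otimes k}$ of weights $n-2q-1$, $n-2q$ and $n-2q+1$. These weights are at most $n-1$. Each of the $k\geq 2$ tensor factors has weight at least $2$, so each has weight at most $n-3$. Lemmas 5 and 1 therefore give
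$$H_q\big((\mathcal W^\vee)^{\otimes k}\big)_{n-q}\cong H_q(\mathcal W^{\otimes k})_{n-q}\cong H_{q+2k}(E)_{n-q},\qquad E=(\mathfrak g^*)^{\otimes k}.$$

Since $E$ is finite-dimensional, $E=E^{\mathfrak g}\oplus\mathfrak gE$. Both summands are $G$-stable, and the second is a sum of nontrivial irreducible representations of $\mathfrak g$. By Lemma 4 with (a) and (b), the second summand contributes no copy of $\Lambda^qV$ in weight $n-q$.

The first summand contributes $\Lambda^{q+2k}V\otimes E^{\mathfrak g}$, which lies in weight $q+2k$. We may thus assume $q+2k=n-q$, and in particular $2k<n$.

The group $SO(n)$ acts trivially on $E^{\mathfrak g}$, so $G$ acts on it through the characters $1$ and $\det$. But $E$ is a sum of spaces of tensors of rank at most $2k$, so Lemma 2 excludes $\det$. The contribution is therefore a sum of copies of $\Lambda^{n-q}V=\Lambda^qV\otimes\det$. This irreducible representation of $G$ is not isomorphic to $\Lambda^qV$, because $q\ne m$. ∎

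## 5. Proof of Proposition B

The derivation $s$ lowers the degree by at most one, since the generators of $\mathcal A$ have degree at most one. Write
$$s=\sigma+\tau+(\text{terms that raise the degree}),$$
where $\sigma$ lowers the degree by one and $\tau$ preserves it. Both are odd derivations. From $s^2=0$ we get $\sigma^2=0$ and $\sigma\tau+\tau\sigma=0$. So $\tau$ induces a derivation $\kappa$ of the cohomology $H(\mathcal A,\sigma)$.

*Step 1: the cohomology of $\sigma$.* We have $\sigma\Phi=0$ for degree reasons. By Lemma 3, $(\sigma f)(\phi)=f(2\phi g_0)$ for $f\in\mathcal R$. So $\sigma:\mathcal R\to\Phi$ has kernel $\mathcal W$.

Its image is the annihilator of those $\phi$ for which $\phi g_0$ has the form $\mathcal L_Yg_0$. By Liouville's theorem these $\phi$ are exactly the affine functions, so the image is $\Phi_{\ge2}$.

Choose a graded $G$-stable complement $\mathcal U$ to $\mathcal W$ in $\mathcal R$. Then
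$$\mathcal A=\big(S\mathcal W\otimes\Lambda\Phi_1\big)\otimes\big(S\mathcal U\otimes\Lambda(\sigma\mathcal U)\big).$$
The differential $\sigma$ vanishes on the first factor. The second factor is a polynomial de Rham complex, with cohomology $\mathbb R$. Hence
$$H(\mathcal A,\sigma)=S\mathcal W\otimes\Lambda\Phi_1 .$$
The class of a $\sigma$-cocycle is obtained by setting the generators in $\mathcal U$ and $\Phi_{\ge2}$ to zero.

*Step 2: the operator $\kappa$.* The space $\Phi_1\cong V$ has the basis $\xi_a(\phi)=d\phi(e_a)$. We claim that
$$\kappa=\sum_aK_a\otimes(\xi_a\wedge\,\cdot\,).\tag{6}$$
Both sides are derivations, so it suffices to check generators. Since $d\phi(e_a)$ does not involve the metric, $s\xi_a=0$.

For $f\in\mathcal W$ we need $\tau f\in\mathcal R\otimes\Phi$ only modulo $\mathcal R\otimes\Phi_{\ge2}$. That is, we need only its values at $\phi=x_a$.

Let $g=g_0+\epsilon h$ with $h\in\mathcal N$, and let $e$ be the standard frame at $0$. The local flow $\psi_t$ of $K_a$ fixes $0$ and $e$. By naturality,
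$$f(e^{2tx_a}g,e)=f\big(\psi_t^*(e^{2tx_a}g),e\big).$$
Since $\mathcal L_{K_a}g_0=-2x_ag_0$, we have
$$\frac d{dt}\Big|_{t=0}\psi_t^*(e^{2tx_a}g)=\mathcal L_{K_a}g+2x_ag=\epsilon\,K_a\cdot h .$$
So $(sf)(g,e;x_a)$ is the differential of $f(\,\cdot\,,e)$ at $g$ in the direction $\epsilon K_a\cdot h$. By Lemma 3 it equals $\epsilon f(K_a\cdot h)+O(\epsilon^2)$. Thus $(\tau f)(x_a)=K_af$, which proves (6).

By (3) and (6), the complex $(S^k\mathcal W\otimes\Lambda\Phi_1,\kappa)$ is, up to sign, the transpose of the Koszul complex of $(S^k\mathcal W)^\vee$. That module is a direct summand of $(\mathcal W^\vee)^{\otimes k}$. So for $1\le q<m$, Lemma 6 gives:
$$\text{the complex }\big((\Lambda^qV\otimes S^k\mathcal W\otimes\Lambda^{i}\Phi_1)^G_n,\ \kappa\big)_{i\ge0}\text{ is exact at }i=q.\tag{7}$$

*Step 3: induction on the degree.* Let $\alpha\in C^{q,q}$ with $s\alpha=0$. Write $\alpha=\alpha^{(k)}+\alpha^{(k+1)}+\cdots$, sorted by degree. Then
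$$\sigma\alpha^{(k)}=0,\qquad\tau\alpha^{(k)}+\sigma\alpha^{(k+1)}=0 .$$
So $\alpha^{(k)}$ has a $\sigma$-cohomology class, and $\kappa$ kills this class. By (7), the class equals $\kappa\beta$ for some
$$\beta\in(\Lambda^qV\otimes S^k\mathcal W\otimes\Lambda^{q-1}\Phi_1)^G_n\subset C^{q,q-1}.$$

Taking $G$-invariants is exact, so $\alpha^{(k)}=\tau\beta+\sigma\gamma$ for some $\gamma\in C^{q,q-1}$ of degree $k+1$. Since $\sigma\beta=0$, the cocycle $\alpha-s(\beta+\gamma)$ has only terms of degree greater than $k$. After finitely many steps we reach $0$. ∎

This completes the proof of the Theorem.

**Remark** (not used above). Proposition B fails if $O(n)$ is replaced by $SO(n)$, although the double complex still makes sense. For $n=6$, the 5-form $\operatorname{tr}(R\wedge R)\wedge d\phi$ is $s$-closed, because the Pontryagin form is conformally invariant. If it were $s$-exact, it would have an $O(n)$-natural primitive, a 5-form of weight $5$. Such a form has at most two factors from $\mathcal R$. Alternating three indices of a tensor in $\mathcal R_w\subset S^wV\otimes S^2V$ gives zero, so every such form vanishes. The Hodge dual of $\operatorname{tr}(R\wedge R)\wedge d\phi$ is therefore an orientation-dependent counterexample with $q=1$.
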